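\documentclass{amsart}
\usepackage{amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\fa}{\mathfrak{A}}
\newcommand{\fb}{\mathfrak{B}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\ind}{\mathrel{\downarrow}}
\newcommand{\nind}{\mathrel{\not\downarrow}}
\newcommand{\ZF}{\mathsf{ZF}}

\title[Labelled growth rates and Lachlan's conjecture]{Labelled growth rates of simple $\omega$-categorical structures and Lachlan's conjecture}
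\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lachlan conjectured that every stable $\omega$-categorical structure is $\omega$-stable, and Hrushovski found a counterexample. We show that counting orbits detects exactly when the conjecture fails: a stable $\omega$-categorical structure is $\omega$-stable if and only if it has $2^{O(n^2)}$ orbits on $n$-tuples. The new direction is the converse of a theorem of Steitz. More generally, we prove that an $\omega$-categorical structure with a simple theory and $2^{O(n^2)}$ orbits on $n$-tuples is one-based and has finite $\SU$-rank. We deduce a corresponding characterization of weakly finite sets without the axiom of choice.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Counting in stable structures}

For an $\omega$-categorical structure $\fa$, let $\ell_n(\fa)$ be the number of orbits of its automorphism group on $n$-tuples of distinct elements. A recurring theme in the study of this \emph{labelled growth rate} is that its gaps are explained by model-theoretic dividing lines. Macpherson \cite{Mac} showed that the independence property forces at least $2^{cn^2}$ orbits for some $c>0$. Bodor, Braunfeld and Hanson \cite{BBH} showed that cellularity and monadic stability are each characterized by a bound on $\ell_n$.

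We do the same for $\omega$-stability among stable structures. Lachlan \cite{La74} proved that superstable $\omega$-categorical structures are $\omega$-stable, and conjectured that stability is enough. The $\omega$-stable ones have a detailed structure theory \cite{CHL}, and Steitz \cite{St} proved that they have $2^{O(n^2)}$ orbits on $n$-tuples. The conjecture was refuted by Hrushovski's stable $\omega$-categorical pseudoplane (see \cite{Wa94}), and no comparable theory is available for the remaining stable structures. We prove that all of them grow too fast to satisfy Steitz's bound.

\begin{theorem}[Corollary \ref{cor:stable}]\label{thm:intro-stable}
Let $\fa$ be an infinite stable $\omega$-categorical structure. Then exactly one of the following holds, the bounds being for all sufficiently large $n$.
\begin{enumerate}
\item $\fa$ is $\omega$-stable and interprets no infinite-dimensional projective space over a finite field, and $\ell_n(\fa)\leq n^{cn}$ for some $c$.
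\item $\fa$ is $\omega$-stable and interprets such a space, and $2^{cn^2}\leq \ell_n(\fa)\leq 2^{dn^2}$ for some $c,d>0$.
\item $\fa$ is not $\omega$-stable, and $\ell_n(\fa)\geq 2^{cn^2}$ for every $c$.
\end{enumerate}
\end{theorem}

Interpretations may use parameters. The bounds in (1) and (2) follow from known results, and the new statement is (3). It says that Lachlan's conjecture is true throughout the range of growth in which $\omega$-stable structures occur.

\subsection{Counting in simple structures}

Stability plays no role in the proof beyond providing a good notion of independence, and our main result is about simple theories.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro-simple}
Let $\fa$ be an infinite $\omega$-categorical structure with a simple theory $T$. Then at least one of the following holds.
\begin{enumerate}
\item $T$ is one-based, and every type has finite $\SU$-rank.
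\item For every $c$, we have $\ell_n(\fa)\geq 2^{cn^2}$ for all sufficiently large $n$.
\end{enumerate}
\end{theorem}

Some hypothesis is needed for (1) even in finite rank, since Hrushovski also constructed supersimple $\omega$-categorical structures of $\SU$-rank $1$ that are not one-based (see \cite{Ev}).

The closest earlier results bound the arity of the language. Koponen \cite{Kop} proved that simple structures homogeneous in a finite binary language are supersimple of finite rank. Baldwin, Freitag and Mutchnik \cite{BFM} proved finite rank and one-basedness for every finite relational language, by distinguishing infinitely many indiscernible sequences over a finite set. Theorem \ref{thm:intro-simple} recovers the binary case, and is incomparable with the result of \cite{BFM}. It puts no bound on the arity, so it covers structures such as vector spaces with bilinear forms, and its growth hypothesis passes to interpretations (Corollary \ref{cor:interpret}).

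The main case of the proof is that of an element of infinite rank. We show that, after naming finitely many parameters, its algebraic closure contains any prescribed number $K$ of independent elements whose forking is non-modular. Each of these has exponentially many types over a suitable set of size $n$, at a rate bounded below by an absolute constant. The $K$ contributions can be made simultaneously, which gives about $2^{Kn^2/16}$ orbits. In finite rank we instead compose $n$ plane curves and recover the order of composition from the result.

Several tools are borrowed. The closure operator $\cl$ below is an instance of $\Sigma$-closure \cite{Wa00,PW}, and Lemma \ref{lem:pure} is a form of its basic property. It is classical that forking is an equivalence relation on a type of weight one. Composing curves is a standard device in work on pseudolinearity, such as \cite{TW}. The walks in Lemma \ref{lem:many} are a variant of the familiar technique of taking independent conjugates alternately over two sets; compare \cite{EPP}.

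\subsection{Choiceless set theory}

In \cite{BBH}, building on work of Plotkin, Truss and Walczak-Typke, growth rates are translated into statements about sets without the axiom of choice. A set is \emph{nebulously $P$} if, roughly, every structure on it in a countable language has the property $P$. There, Steitz's theorem is used to bound the size of well-orderable families of relations on a nebulously $\omega$-stable set. We obtain the converse.

\begin{theorem}[Theorem \ref{thm:ZF}]
$(\ZF)$ A nebulously stable set $X$ is nebulously $\omega$-stable if and only if, for every family $(C_n)_{n\in\omega}$ with $C_n\subseteq\mathcal P(X^n)$ and $\bigcup_n C_n$ well-orderable, there is a $k$ such that $|C_n|\leq 2^{2^{kn^2}}$ for all $n$.
\end{theorem}

\section{Preliminaries}

\subsection{Growth rates}

Until Section \ref{sec:ZF}, $\fa$ is a countably infinite $\omega$-categorical structure with theory $T$. We write $\ell_n=\ell_n(\fa)$, and $s_n=s_n(\fa)$ for the number of orbits on all $n$-tuples, which is the number of $n$-types of $T$. Both sequences are non-decreasing. Logarithms are to base $2$.

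We work in a monster model of $T^{\mathrm{eq}}$. \emph{Elements} are imaginaries, and those of the home sort are \emph{real}. Finite tuples are treated as elements. All named parameter sets are finite, unless they are given as closures. Each sort has finitely many types over a finite set $B$, so its $B$-invariant subsets are $B$-definable.

\begin{observation}\label{obs:count}
We have $\ell_n\leq s_n\leq n^n\ell_n$. If $B$ is definable over $\beta$ real elements and a sort $S$ is a quotient of a set of real $r$-tuples, then $S$ has at most $s_{r+\beta}$ types over $B$.
\end{observation}

\begin{fact}\label{fact:classical}
\leavevmode
\begin{enumerate}
\item (Lachlan \cite{La74}) If $T$ is superstable, then it is $\omega$-stable.
\item (Steitz \cite{St}) If $T$ is $\omega$-stable, then there is a $k$ with $s_n\leq 2^{kn^2}$ for all $n$.
\end{enumerate}
\end{fact}

\subsection{Forking in simple $\omega$-categorical theories}

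From now on $T$ is simple, and $a\ind_B C$ denotes forking independence. We use the forking calculus and the Lascar inequalities for $\SU$-rank freely; see \cite{Kim,Wa00}. A \emph{Morley sequence of $a$ over $B$} is an infinite $\acl(B)$-indiscernible sequence of realizations of $\tp(a/\acl(B))$ that is independent over $B$.

By $\omega$-categoricity, Lascar strong types over $B$ are types over $\acl(B)$, and their canonical bases are imaginaries. The standard facts therefore take the following form.

\begin{fact}\label{fact:simple}
\leavevmode
\begin{enumerate}
\item (Independence theorem) Suppose $C_1\ind_B C_2$, $a_1\equiv_{\acl(B)}a_2$, and $a_i\ind_B C_i$ for $i=1,2$. Then there is an $a$ with $a\ind_B C_1C_2$ and $a\equiv_{\acl(B)C_i}a_i$ for $i=1,2$.
\item The canonical base $d=\Cb(a/B)$ of $\tp(a/\acl(B))$ lies in $\acl(B)$ and satisfies $a\ind_d B$. If $C\subseteq\acl(B)$ and $a\ind_C B$, then $d\in\acl(C)$. Moreover, $d$ is algebraic over any Morley sequence of $a$ over $B$.
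\item If $a\ind_C D$ and $a\ind_D C$, then $a$ is independent from $CD$ over $\acl(C)\cap\acl(D)$.
\item If $ab\equiv_B ac$ and $a\ind_{Bb}c$, then $a\ind_{Bc}b$.
\end{enumerate}
\end{fact}

Part (3) follows from the existence of canonical bases, and (4) from the characterization of forking by local ranks. We also need two finiteness properties.

\begin{lemma}\label{lem:finite}
\leavevmode
\begin{enumerate}
\item For any $b$, the set $\acl(b)$ has only finitely many algebraically closed subsets. In particular, each is the algebraic closure of a finite set.
\item For any $B$ and sorts $S,S'$ there is a $\lambda\in\omega$ such that no element of $S$ forks over $B$ with each of $\lambda$ elements of $S'$ that are independent over $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given an algebraically closed subset, take a conjugate $b'$ of $b$ over it that is independent from $b$ over it. The subset is then $\acl(b)\cap\acl(b')$. This depends only on $\tp(b'/\acl(b))$, for which there are finitely many possibilities.

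(2) Independence over $B$ of tuples from given sorts is a $B$-definable condition. If there is no bound, compactness gives an element that forks over $B$ with every term of a $B$-independent sequence of length $\omega_1$. This contradicts local character.
\end{proof}

The type $\tp(a/B)$ is \emph{one-based} if $\Cb(\bar a/C)\in\acl(\bar aB)$ for every tuple $\bar a$ of its realizations and every $C\supseteq B$. The theory is one-based if all types are.

Wagner \cite{Wa04} proved that a type analysable in one-based types is one-based. A type of finite rank is analysable in types of rank $1$, each of which is based on a finite set. By de Piro and Kim \cite{dPK}, a Lascar strong type of rank $1$ is one-based if and only if it is linear, meaning that its plane curves have canonical bases of rank at most $1$. Together these give the following.

\begin{fact}[\cite{dPK,Wa04}]\label{fact:curve}
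Suppose some type of finite $\SU$-rank is not one-based. Then there are $B,a,b,c$ such that $a\equiv_{\acl(B)}b$, $\SU(a/B)=\SU(ab/Bc)=1$, $c=\Cb(ab/Bc)$, and $\SU(c/B)\geq 2$.
\end{fact}

\begin{definition}
Let $\cl(B)$ be the set of elements of finite $\SU$-rank over $B$. An element outside $\cl(B)$ is \emph{large} over $B$.
\end{definition}

By the Lascar inequalities, $\cl(B)$ is algebraically closed, and $\cl(BC)=\cl(B)$ whenever $C\subseteq\cl(B)$. If $a\ind_B C$, then $a$ is large over $B$ if and only if it is large over $BC$.

\section{Types of rank at most $\omega$}

\subsection{Finite rank}

\begin{proposition}\label{prop:finite-rank}
If some type of finite $\SU$-rank is not one-based, then there is an $\varepsilon>0$ with $\log s_n\geq\varepsilon n^2\log n$ for all sufficiently large $n$.
\end{proposition}

\begin{proof}
Take $B,a,b,c$ from Fact \ref{fact:curve}, and work over $B$. Since $\SU(abc)\geq3$, we have $c\notin\acl(ab)$. If $a\in\acl(c)$, then comparing ranks gives $ab\ind_a c$, so $c\in\acl(a)$, which is impossible. Thus $a\ind c$, and similarly $b\ind c$, so $a$ and $b$ are interalgebraic over $c$. Also $a\ind b$, since otherwise $\SU(ab)=1$ and $c$ would be algebraic. We will use the following property of $z=ab$:
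\begin{equation}\label{eq:curve}
\text{if }z'\equiv_c z\text{ and }z'\ind_z c,\text{ then }z'\in\acl(z).
\end{equation}
Indeed, if $z'\notin\acl(zc)$, then $z'\ind_c z$ by rank, and Fact \ref{fact:simple}(2,3) gives $c\in\acl(z)$. So $z'\in\acl(zc)$, and then $z'\in\acl(z)$ by independence.

Let $C=\{c_1,\dots,c_n\}$ be an independent set of realizations of $\tp(c/\acl(B))$. A \emph{chain} for a permutation $\sigma$ of $\{1,\dots,n\}$ is a sequence $x_0,\dots,x_n$ with $x_0\ind C$ and $x_{i-1}x_ic_{\sigma(i)}\equiv abc$ for all $i$. Its terms are interalgebraic over $C$, so each is independent from $C$.

Chains exist for every $\sigma$. To see this, we may assume $\sigma$ is the identity, and we build the chain using types over $\acl(B)$. Suppose $x_0,\dots,x_{i-1}$ have been chosen, each independent from $c_1\dots c_{i-1}$. The independence theorem gives $x'\equiv_{\acl(B)c_1\dots c_{i-1}}x_{i-1}$ with $x'c_i\equiv_{\acl(B)} ac$ and $x'\ind c_1\dots c_i$. Move the partial chain by an automorphism fixing $\acl(B)c_1\dots c_{i-1}$ so that $x_{i-1}=x'$, and choose $x_i$ with $x_{i-1}x_ic_i\equiv_{\acl(B)}abc$.

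We claim that $\tp(x_0x_n/C)$ determines $\sigma$. It suffices to consider a chain $(x_i)$ for the identity and a chain $(x'_i)$ for $\sigma$ with $x_0'=x_0$ and $x_n'=x_n$. Fix $i$, let $\sigma(j)=i$, and put
\[
z=x_{i-1}x_i,\qquad z'=x'_{j-1}x'_j,\qquad C^-=C\setminus\{c_i\}.
\]
Then $zc_i\ind C^-$. Over $C^-$, both $x_{i-1}$ and $x'_{j-1}$ are interalgebraic with $x_0$, and both $x_i$ and $x'_j$ with $x_n$. Hence $z'\ind_z c_i$, and \eqref{eq:curve} gives $z'\in\acl(z)$. Therefore
\[
x'_{j-1}\in\acl(z)\cap\acl(x_{i-1}C^-)=\acl(x_{i-1}),
\]
so $x'_{j-1}$ and $x_{i-1}$ are interalgebraic.

Now let $h\neq i$ and $D=C\setminus\{c_h\}$. If $h>i$, then $x_{i-1}\in\acl(x_0D)$. If $h<i$, then over $D$ the element $x_0$ is interalgebraic with $x_{h-1}$, and $x_{i-1}$ with $x_h$. As $x_{h-1},x_h,D$ are independent, $x_{i-1}\notin\acl(x_0D)$. The same test, applied to $x'_{j-1}$, decides whether $c_h$ precedes $c_i$ in the second chain. So $c_i$ has the same predecessors in both chains. Since $i$ was arbitrary, $\sigma$ is the identity.

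Thus at least $n!$ types of pairs occur over $C$. Listing $C$ followed by $n$ such pairs gives at least $(n!)^n$ types. By Observation \ref{obs:count}, $s_{rn+\beta}\geq(n!)^n$ for constants $r$ and $\beta$, and the result follows by monotonicity.
\end{proof}

\subsection{Rank $\omega$}

\begin{proposition}\label{prop:omega}
If every type of finite $\SU$-rank is one-based, then no type over a finite set has $\SU$-rank $\omega$.
\end{proposition}

\begin{proof}
Suppose $\SU(x/B)=\omega$, so that every forking extension has finite rank. There are finitely many types of pairs over $B$, so some $r\in\omega$ bounds $\SU(x'/Bx)$ for all $x'\equiv_B x$ with $x'\nind_B x$. Choose $C\supseteq B$ with $r<\SU(x/C)<\omega$, and a Morley sequence of $x$ over $C$. Its terms are pairwise independent over $B$ by the choice of $r$. The whole sequence is dependent over $B$ by Lemma \ref{lem:finite}(2). Let $k\geq2$ be maximal such that $k$ terms are independent, and move the first $k-2$ terms into $B$.

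We now work over the new $B$. We have an $\acl(B)$-indiscernible sequence $(x_i)_{i<\omega}$ of pairwise independent elements of rank $\omega$, each in the $\cl$-closure of any two others. Let $X$ be the set of realizations of $\tp(x_0)$. Then $\cl$ induces a pregeometry on $X$, whose independent sets are those that are independent for forking.

For independent $y_1,\dots,y_m\in X$, write $[y_1,\dots,y_m]$ for the definable set $X\cap\cl(y_1\dots y_m)$, and also for its canonical parameter. For $m=1,2$ we call these sets points and lines. Every $y\in F=[y_1,\dots,y_m]$ has finite rank over the parameter $F$, because a non-forking extension of $\tp(y/F)$ to $y_1\dots y_m$ is still realized in $F$.

The points $[x_i]$ are distinct and all lie on the line $L_0=[x_0,x_1]$. By indiscernibility,
\begin{equation}\label{eq:line}
[x_0]\notin\acl(L_0x_1)\quad\text{and}\quad[x_1]\notin\acl(L_0x_0).
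\end{equation}
The independence theorem gives independent $w,y,y'$ with $wy\equiv wy'\equiv yy'\equiv x_0x_1$. Put
\[
P=[y],\qquad L=[y,y'],\qquad L'=[w,y'],\qquad G=[w,y,y'].
\]
By \eqref{eq:line} and $w\ind yy'$, we have $P\notin\acl(Ly'w)$. As $G\in\dcl(Lw)$, it follows that $P\notin\acl(GL)$. Similarly $[y']\notin\acl(L'wy)$. Since $[y']=L\cap L'$ and $G,P\in\dcl(L'y)$, it follows that $L\notin\acl(GP)$.

On the other hand, $\tp(P/G)$ has finite rank and so is one-based. Thus $\Cb(P/GL)\in\acl(GP)$. Take $P'\equiv_{\acl(GL)}P$ with $P'\ind_{GL}P$. Then $P'\ind_{GP}L$. But $P$ and $P'$ are distinct points of $L$, so $L\in\dcl(PP')$. Hence $L\in\acl(GP)$, a contradiction.
\end{proof}

\section{Types of infinite rank}

\subsection{Splitting a large element}

In this subsection we assume that no type over a finite set has $\SU$-rank $\omega$. By the finite character of forking, this gives:
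\begin{itemize}
\item[$(\ast)$] If $e$ is large over $B$, then there is a $v$ such that $e\nind_B v$ and $e$ is large over $Bv$.
\end{itemize}

\begin{definition}
An element $e$ is \emph{pure} over $B$ if $\acl(eB)\cap\cl(B)=\acl(B)$.
\end{definition}

If $e$ is pure over $B$, then every element of $\acl(eB)\setminus\acl(B)$ is pure and large over $B$. By Lemma \ref{lem:finite}(1), any $e$ can be made pure by adding to $B$ a generator of $\acl(eB)\cap\cl(B)$. This does not change $\cl(B)$.

\begin{lemma}\label{lem:pure}
Suppose $e$ is pure over $B$, $e\ind_B C$, and $f\in\cl(BC)$. Then $e\ind_B Cf$. In particular, $e$ is pure over $BC$.
\end{lemma}

\begin{proof}
Let $d=\Cb(Cf/eB)$, and let $(C_if_i)$ be a Morley sequence of $Cf$ over $eB$. Then $d\in\cl(BC_1\dots C_l)$ for some $l$. Also $e\ind_B C_1\dots C_l$ and $d\in\acl(eB)$, so $d\in\cl(B)$. By purity $d\in\acl(B)$, which gives $e\ind_B Cf$. If moreover $f\in\acl(eBC)$, it follows that $f\in\acl(BC)$.
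\end{proof}

The next lemma turns forking into a large common imaginary, at the cost of adding parameters.

\begin{lemma}\label{lem:common}
Suppose $u$ is pure over $B$ and $x\nind_B u$. Then there are $D$ with $D\ind_{uB}x$ and $c\in\acl(xBD)\cap\acl(uBD)$ such that $c$ is large over $BD$.
\end{lemma}

\begin{proof}
Call a pair $(D,e)$ \emph{admissible} if
\[
D\ind_{uB}x,\qquad e\in\acl(uBD),\qquad e\in\cl(xBD)\setminus\cl(BD).
\]
To find one, let $d=\Cb(x/uB)$, which is large over $B$ by purity. Let $x=x_0,x_1,\dots$ be a Morley sequence of $x$ over $uB$. Since $d$ is algebraic over $x_1,x_2,\dots$, there is a largest $j\geq0$ with $d\notin\cl(Bx_1\dots x_j)$. By indiscernibility $d\in\cl(Bx_0\dots x_j)$, so $(x_1\dots x_j,d)$ is admissible.

Choose an admissible pair with $\SU(e/xBD)$ minimal. After adding to $D$ a generator of $\acl(eBD)\cap\cl(BD)$, we may assume that $e$ is pure over $BD$. Any element of $\acl(eBD)\cap\acl(xBD)$ outside $\acl(BD)$ can then serve as $c$. Suppose there is none.

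By $(\ast)$, there is a $v$ with $e\nind_{BD}v$ and $e$ large over $BDv$. By extension we may take $v\ind_{eBD}ux$. Then $Dv\ind_{uB}x$, so $(Dv,e)$ is admissible. By minimality, $\SU(e/xBDv)=\SU(e/xBD)$. This rank is finite, so $v\ind_{xBD}e$. We also have $v\ind_{eBD}x$, and Fact \ref{fact:simple}(3) gives $v\ind_{BD}e$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:split}
If $x$ is large over $B$, then there are $C\supseteq B$ and $c_1,c_2\in\acl(xC)$ that are independent over $C$ and both large over $C$.
\end{proposition}

\begin{proof}
Suppose not. Enlarging $B$, we may assume that $x$ is pure over $B$. In the following three claims, $C$ is any finite set containing $B$.

\medskip\noindent\emph{Claim 1. If $y\in\acl(xC)$ is pure over $C$, and each of $u_1,u_2$ forks with $y$ over $C$, then $u_1\nind_C u_2$.}

Suppose $u_1\ind_C u_2$. Let $f_i$ generate $\acl(u_iC)\cap\cl(C)$, and put $C'=Cf_1f_2$. Then $u_1\ind_{C'}u_2$. By Lemma \ref{lem:pure}, each $u_i$ is pure over $C'$, and $y\ind_C C'$. So each $u_i$ still forks with $y$ over $C'$.

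Lemma \ref{lem:common} gives $D_i\ind_{u_iC'}y$ and $c_i\in\acl(yC'D_i)\cap\acl(u_iC'D_i)$, large over $C'D_i$. Conjugating $D_ic_i$ over $yu_iC'$, we may assume that $D_1\ind_{u_1C'}yu_2$ and $D_2\ind_{u_2C'}yu_1D_1$. Then $u_1D_1\ind_{C'}u_2D_2$. Hence $c_1$ and $c_2$ are independent and large over $C'D_1D_2$, contrary to our assumption.

\medskip\noindent\emph{Claim 2. If $y\in\acl(xC)\setminus\acl(C)$ is pure over $C$, then forking over $C$ is a $C$-definable equivalence relation on the realizations of $\tp(y/C)$. The class of $y$, which we denote by $y_C$, lies in $\dcl(yC)\setminus\acl(C)$.}

The conclusion of Claim 1 depends only on $\tp(y/C)$, and it gives transitivity. The terms of a Morley sequence lie in distinct classes, so $y_C$ has infinitely many conjugates over $C$.

\medskip\noindent\emph{Claim 3. If $y,z\in\acl(xC)$, then $y\in\cl(zC)$ or $z\in\cl(yC)$.}

Suppose not, and let $C'\supseteq C$ generate $\acl(xC)\cap\cl(yC)\cap\cl(zC)$. Then $x$ is pure over $C'$, both $y$ and $z$ are large over $C'$, and $\acl(yC')\cap\acl(zC')=\acl(C')$. By our assumption, $y\nind_{C'}z$. If $y'\equiv_{zC'}y$, then both $y$ and $y'$ fork with $z$, so $y'\nind_{C'}y$ by Claim 1 applied to $z$. Therefore $y_{C'}\in\dcl(zC')$. So $y_{C'}\in\acl(C')$, contradicting Claim 2.

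\medskip
Now let $y=x_B$. It is pure and large over $B$, and any two distinct realizations of $\tp(y/B)$ are independent over $B$. By $(\ast)$, choose $C\supseteq B$ such that $y\nind_B C$ and $y$ is large over $C$. A Morley sequence $(y_i)$ of $y$ over $C$ is pairwise independent over $B$, but dependent by Lemma \ref{lem:finite}(2). Let $k\geq 2$ be minimal such that $y_0,\dots,y_k$ are dependent over $B$. We may assume $y_k=y$.

Put $E=y_0\dots y_{k-2}$. Then $y\ind_B E$, so $y$ is pure over $BE$, and we may form $z=y_{BE}$. The elements $y_{k-1}$ and $y$ are conjugate and dependent over $BE$, so $z\in\dcl(BEy_{k-1})$. As $y$ is large over $Cy_0\dots y_{k-1}$, we conclude that
\begin{equation}\label{eq:fibre}
y\notin\cl(BEz).
\end{equation}

Let $\lambda$ be given by Lemma \ref{lem:finite}(2) for $B$, the sort of pairs of conjugates of $y$, and the sort of $E$. Choose conjugates $E_1z_1,\dots,E_\lambda z_\lambda$ of $Ez$ over $yB$ that are independent over $yB$. Then $y,E_1,\dots,E_\lambda$ are independent over $B$. Put $W=BE_1\dots E_\lambda$.

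We show that $y\in\dcl(Wz_1\dots z_\lambda)$. Suppose $y'\neq y$ is a conjugate of $y$ over this set. Then $y\ind_B y'$. For each $i$, the element $z_i\notin\acl(BE_i)$ is definable over $yBE_i$ and over $y'BE_i$, so $y\nind_{BE_i}y'$. Hence $yy'$ forks over $B$ with every $E_i$, contrary to the choice of $\lambda$.

By Claim 3, the sets $\cl(z_iW)$ form a chain, so $y\in\cl(z_jW)$ for some $j$. But $y\ind_{BE_j}W$ and $z_j\in\dcl(yBE_j)$, so $y\ind_{BE_jz_j}W$. Thus $y\in\cl(BE_jz_j)$, contradicting \eqref{eq:fibre}.
\end{proof}

We next iterate the splitting and record the property of the pieces that will be used for counting.

\begin{definition}
A pair $(c,u)$ is \emph{non-modular} over $B$ if $c\nind_B u$ and $\acl(cB)\cap\acl(uB)=\acl(B)$. We call $\tp(c/B)$ non-modular if there is such a $u$.
\end{definition}

\begin{lemma}\label{lem:nonmod}
\leavevmode
\begin{enumerate}
\item If $(c,u)$ is non-modular over $B$, $W\supseteq B$, and $cu\ind_B W$, then $(c,u)$ is non-modular over $W$. Hence non-forking extensions of non-modular types are non-modular.
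\item If $c$ is large over $B$, then $\tp(c/Bf)$ is non-modular for some $f\in\acl(cB)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By transitivity $c\nind_W u$. If $e\in\acl(cW)\cap\acl(uW)$, then $eW\ind_{cB}u$ and $eW\ind_{uB}c$. By Fact \ref{fact:simple}(3), $eW\ind_B cu$, so $e\in\acl(W)$.

(2) There are arbitrarily long chains $B=C_0\subseteq\dots\subseteq C_l$ with $c\nind_{C_i}C_{i+1}$ for all $i<l$. By Lemma \ref{lem:finite}(1), in a long enough chain the sets $\acl(cB)\cap\acl(C_i)$ and $\acl(cB)\cap\acl(C_{i+1})$ agree for some $i$. Let $f$ generate this set. Then $(c,C_{i+1})$ is non-modular over $Bf$.
\end{proof}

\begin{corollary}\label{cor:pieces}
If $x$ is large over $\emptyset$, then for every $K\geq1$ there are $B$ and $c_1,\dots,c_K\in\acl(xB)$, independent over $B$, such that each $\tp(c_i/B)$ is non-modular.
\end{corollary}

\begin{proof}
We first find $K$ independent large elements by induction, starting from $x$. Given $c_1,\dots,c_K$ over $B$, Proposition \ref{prop:split} gives $D$ and $c',c''\in\acl(c_1BD)$ that are independent and large over $BD$. Conjugating over $c_1B$, we may assume that $D\ind_{c_1B}c_2\dots c_K$. Then $c',c'',c_2,\dots,c_K$ are independent and large over $BD$.

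Now choose $f_i\in\acl(c_iB)$ by Lemma \ref{lem:nonmod}(2), and add all the $f_i$ to $B$. The $c_i$ remain independent, and their types are non-modular by Lemma \ref{lem:nonmod}(1).
\end{proof}

\subsection{Counting types from non-modularity}

The rate $2^{m/2}$ in the next lemma does not depend on the type. The auxiliary set $W$ will let us apply the lemma to several independent elements at once.

\begin{lemma}\label{lem:many}
Suppose $\tp(c/B)$ is non-modular. There is a $\lambda$ such that the following holds for all $m\geq\lambda$ and all $W\supseteq B$ with $c\ind_B W$. There are finite non-empty sets $P,Q$ of realizations of $\tp(c/W)$ such that
\[
PQ\ind_B W,\qquad |P|\leq 2m,\qquad |Q|\geq 2^{m/2},
\]
and the elements of $Q$ have pairwise distinct types over $BP$.
\end{lemma}

\begin{proof}
Let $(c,u)$ be non-modular over $B$. By Lemma \ref{lem:finite}(2), choose $\lambda$ such that no element in the sort of $c$ or of $u$ forks over $B$ with each of $\lambda$ independent elements in the sort of $c$. Given $W$, we may assume $cu\ind_B W$, so $(c,u)$ is non-modular over $W$. Put $p=\tp(c/W)$.

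Call a tuple \emph{free} if it is independent from $W$ over $B$. Among subtuples of a free tuple, the same independence statements hold over $B$ as over $W$. Also, if $H,H'$ are free tuples with a common subtuple $J$ and $H\ind_{JW}H'$, then $HH'$ is free. Indeed, transitivity gives $H'\ind_{JB}HW$, and hence $HH'\ind_B W$. Every configuration below is built by such amalgamations, and so is free. Independence is over $W$ unless stated otherwise. A \emph{circuit} is a free, minimal dependent set of realizations of $p$.

\medskip\noindent\emph{Step 1. There is a circuit of size between $3$ and $\lambda$.}

A \emph{walk} of length $n$ is a free sequence $v_0,\dots,v_n$ in which each consecutive pair realizes $\tp(cu/W)$ in one of its two orders, and
\[
v_0\dots v_{i-1}\ind_{v_iW}v_{i+1}\dots v_n\qquad(0<i<n).
\]
We show that every sufficiently long walk has independent ends. There are finitely many types of pairs, so in a long walk $v_hv_n\equiv_W v_iv_n$ for some $h<i<n$. We have $v_n\ind_{v_iW}v_h$, and so $v_n\ind_{v_hW}v_i$ by Fact \ref{fact:simple}(4). Moreover,
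\[
\acl(v_hW)\cap\acl(v_iW)\subseteq\acl(v_hW)\cap\acl(v_{h+1}W)=\acl(W).
\]
By Fact \ref{fact:simple}(3), $v_n\ind_W v_i$, and therefore $v_n\ind_W v_0$.

Among the walks with $v_n\models p$ and $v_0\nind_W v_n$, choose one of maximal length. Such walks exist, since $u,c$ is one. Take a Morley sequence of this walk over $v_0W$, and let $y_1,y_2,\dots$ be the last terms of the copies. Two copies, joined at $v_0$, form a walk of length $2n$. By maximality the $y_i$ are pairwise independent. Each forks with $v_0$, also over $B$, so $y_1,\dots,y_\lambda$ are dependent. A minimal dependent subset is the required circuit.

\medskip\noindent\emph{Step 2. Stars of every scale.}

A \emph{star of size $N$} is a free tuple $(y;H)$ of realizations of $p$ such that $H$ is an independent set of size $N$, and $y\nind_{W(H\setminus\{a\})}a$ for every $a\in H$. We show that for each $m\geq\lambda$ there is a star with $m/2\leq N\leq m$.

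Let $\{y\}\cup H$ be a circuit with $|H|=k\geq2$, and let $(H_i)$ be a Morley sequence of $H$ over $yW$. By Lemma \ref{lem:finite}(2), there is a largest $t\geq1$ such that $H_1,\dots,H_t$ are independent.

For $1\leq j\leq t$, the tuple $(y;H_1\dots H_j)$ is a star of size $jk$. Otherwise some $a\in H_i$ would be independent from $y$ together with the rest of $H_1\dots H_j$, whereas $\{y\}\cup H_i$ is a circuit.

Furthermore, $H_1\cup\dots\cup H_{t+1}$ is a circuit. It is dependent by the choice of $t$. If we delete $a\in H_i$, then $H_i\setminus\{a\}$ is independent from $y$, and hence from the union of the other $t$ blocks. That union is an independent set by indiscernibility.

We may thus repeat the construction with $k'=(t+1)k-1$ in place of $k$, and $tk<k'\leq2tk$. Starting from Step 1, we obtain an unbounded sequence of sizes of stars. It begins below $\lambda$, and each term is at most twice the previous one. This proves the assertion.

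\medskip\noindent\emph{Step 3. Doubling.}

Take a star $(y;a_1^0,\dots,a_N^0)$ with $m/2\leq N\leq m$. For $j=1,\dots,N$ in turn, let
\[
R_j=\{a_i^0:i\neq j\}\cup\{a_i^1:i<j\},
\]
and choose $a_j^1\equiv_{WR_j}a_j^0$ with $a_j^1\ind_{WR_j}a_j^0$. The set $P$ of all $2N$ elements $a_j^0,a_j^1$ is free and independent. By induction on $j$, all the tuples $a^\sigma=(a_1^{\sigma(1)},\dots,a_N^{\sigma(N)})$, for $\sigma\in\{0,1\}^N$, have the same type over $W$.

For each $\sigma$ in turn, choose $y_\sigma$ with $y_\sigma a^\sigma\equiv_W ya_1^0\dots a_N^0$, independent over $Wa^\sigma$ from $P$ and the elements already chosen. Let $Q$ be the set of all $y_\sigma$. Then $PQ$ is free. Since $P$ is independent and $(y_\sigma;a^\sigma)$ is a star, for $a\in P$ we have
\[
y_\sigma\nind_{W(P\setminus\{a\})}a\iff a\text{ occurs in }a^\sigma.
\]
By freeness the same holds with $B$ in place of $W$. So $\tp(y_\sigma/BP)$ determines $\sigma$.
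\end{proof}

\begin{proposition}\label{prop:count}
Suppose $x$ is real, $c_1,\dots,c_K\in\acl(xB)$ are independent over $B$, and each $\tp(c_i/B)$ is non-modular. Then
\[
\liminf_{n\to\infty}\frac{\log s_n}{n^2}\geq\frac K{16}.
\]
\end{proposition}

\begin{proof}
Let $q=\tp(c_1\dots c_K/B)$, and let $m$ be large enough for Lemma \ref{lem:many} to apply to every $\tp(c_i/B)$. We construct sets $Z_i=P_i\cup Q_i$ in turn, so that after step $i$:
\begin{itemize}
\item $Z_1,\dots,Z_i,c_{i+1},\dots,c_K$ are independent over $B$, and
\item every tuple in $Z_1\times\dots\times Z_i\times\{c_{i+1}\}\times\dots\times\{c_K\}$ realizes $q$.
\end{itemize}
At step $i$, obtain $P_i$ and $Q_i$ by applying Lemma \ref{lem:many} to $c_i$ with $W=BZ_1\dots Z_{i-1}c_{i+1}\dots c_K$. Both conditions are preserved, because $Z_i\ind_B W$ and every element of $Z_i$ realizes $\tp(c_i/W)$.

Choose $e_1,\dots,e_{2m}\in P_1\times\dots\times P_K$ so that every element of every $P_i$ occurs as a coordinate. The tuples in $Q_1\times\dots\times Q_K$ realize $q$ and have pairwise distinct types over $Be_1\dots e_{2m}$. There are at least $2^{Km/2}$ of them. Following $e_1,\dots,e_{2m}$ by any $2m$ of these, we obtain at least $2^{Km^2}$ types over $B$ of sequences of $4m$ realizations of $q$.

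Let $\mu$ be the number of conjugates of $c_1\dots c_K$ over $xB$. For each realization $e$ of $q$ there is a real $x'$ with $x'e\equiv_B xc_1\dots c_K$, and each $x'$ serves for at most $\mu$ values of $e$. Hence there are at least $\mu^{-4m}2^{Km^2}$ types of real $4m$-tuples over $B$. By Observation \ref{obs:count},
\[
s_{4m+\beta}\geq\mu^{-4m}2^{Km^2},
\]
where $\beta$ and $\mu$ do not depend on $m$. The result follows by monotonicity.
\end{proof}

\subsection{The gap}

We can now combine the cases.

\begin{theorem}\label{thm:main}
Let $\fa$ be an infinite $\omega$-categorical structure with a simple theory $T$. Then either $T$ is one-based and every type has finite $\SU$-rank, or $\log\ell_n(\fa)/n^2\to\infty$.
\end{theorem}

\begin{proof}
Suppose $\liminf\log\ell_n/n^2$ is finite. By Observation \ref{obs:count}, so is $\liminf\log s_n/n^2$. By Proposition \ref{prop:finite-rank}, every type of finite rank is one-based. By Proposition \ref{prop:omega}, no type over a finite set has rank $\omega$.

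If some real element were large over $\emptyset$, then Corollary \ref{cor:pieces} and Proposition \ref{prop:count} would give $\liminf\log s_n/n^2\geq K/16$ for every $K$. So all real elements have finite rank. By the Lascar inequalities every type has finite rank, and hence is one-based.
\end{proof}

\begin{corollary}\label{cor:stable}
Every infinite stable $\omega$-categorical structure $\fa$ satisfies exactly one of the alternatives of Theorem \ref{thm:intro-stable}. In particular, $\fa$ is $\omega$-stable if and only if $\ell_n(\fa)\leq2^{O(n^2)}$.
\end{corollary}

\begin{proof}
If $\fa$ is not $\omega$-stable, then it is not superstable by Fact \ref{fact:classical}(1). So some type has infinite rank, and Theorem \ref{thm:main} gives (3).

Suppose $\fa$ is $\omega$-stable. Then Fact \ref{fact:classical}(2) gives the upper bound in (2). In an infinite-dimensional projective space there are at least $2^n$ types of points over $n$ independent points, distinguished by the least subset that spans the point. If $\fa$ interprets such a space, then $s_{rn+\beta}\geq2^{n^2}$ for constants $r$ and $\beta$, which gives the lower bound in (2).

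Otherwise, by the classification of strictly minimal sets \cite{CHL}, all strictly minimal sets interpretable in $\fa$ are indiscernible sets. Lachlan \cite{La87} proved that an $\omega$-stable $\omega$-categorical structure with this property is interpretable in $(\mathbb Q;<)$. Since $s_n(\mathbb Q;<)\leq n^n$, Observation \ref{obs:count} gives (1).
\end{proof}

\begin{corollary}\label{cor:interpret}
Let $\fb$ be any $\omega$-categorical structure with $\ell_n(\fb)\leq2^{O(n^2)}$. Then every structure with a simple theory that is interpretable in $\fb$ over finitely many parameters is one-based and has finite $\SU$-rank. Every stable one is $\omega$-stable.
\end{corollary}

\begin{proof}
By Observation \ref{obs:count}, the bound passes to such interpretations. Apply Theorem \ref{thm:main} and Corollary \ref{cor:stable}.
\end{proof}

\begin{remark}
For types of infinite rank, our proof gives no explicit rate at which $\log\ell_n/n^2$ tends to infinity, because it does not bound the size of $B$ in Corollary \ref{cor:pieces} in terms of $K$. We do not know whether every simple $\omega$-categorical structure that is not one-based has at least doubly exponential growth.
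\end{remark}

\section{Weakly finite sets}\label{sec:ZF}

We work in $\ZF$, and code theories in countable languages as subsets of $\omega$. Following \cite[Definition 5.1]{BBH}, a set $X$ is \emph{nebulously $P$} if, whenever $T$ is the theory of a structure with domain $X$ in a countable language, $T$ has the property $P$ in the inner model $L[T]$. This inner model satisfies the axiom of choice.

\begin{definition}
A set $X$ is \emph{quadratically bounded} if for every family $(C_n)_{n\in\omega}$ with $C_n\subseteq\mathcal P(X^n)$ and $\bigcup_nC_n$ well-orderable, there is a $k$ such that $|C_n|\leq2^{2^{kn^2}}$ for all $n$.
\end{definition}

\begin{theorem}\label{thm:ZF}
$(\ZF)$ Let $X$ be a set.
\begin{enumerate}
\item If $X$ is nebulously simple and quadratically bounded, then it is nebulously one-based and of finite $\SU$-rank.
\item If $X$ is nebulously stable, then it is nebulously $\omega$-stable if and only if it is quadratically bounded.
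\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $X$ is infinite. Suppose it is quadratically bounded, and let $T$ be the theory of a structure on $X$ in a countable language. Let $C_n$ be the Boolean algebra of $\emptyset$-definable subsets of $X^n$. The union of the $C_n$ is countable, so there is a $k$ such that each $C_n$ is finite with at most $2^{kn^2}$ atoms.

This is an arithmetical statement about $T$, as it bounds the number of formulas in $n$ variables up to equivalence modulo $T$. So it holds in $L[T]$, where $T$ is therefore $\omega$-categorical with at most $2^{kn^2}$ types in $n$ variables. Applying Theorem \ref{thm:main} and Corollary \ref{cor:stable} inside $L[T]$ proves (1) and one direction of (2).

The other direction, that nebulously $\omega$-stable sets are quadratically bounded, is \cite[Proposition 5.9]{BBH} together with the remark following it.
\end{proof}

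\end{document}
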